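\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title{Complete embedded minimal hypersurfaces in positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every dimension, that a complete embedded minimal hypersurface in a closed manifold of positive Ricci curvature is compact if its second fundamental form grows at most linearly, and that every minimal lamination of such a manifold is a single closed hypersurface.
\end{abstract}
\maketitle

\section{Introduction}

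The Calabi--Yau problem asks when a complete minimal hypersurface has to be proper. Jorge and Xavier \cite{JX} and Nadirashvili \cite{Na} showed that immersed surfaces in $\RR^3$ can be very far from proper. Embedded surfaces behave better: a complete embedded minimal surface in $\RR^3$ is proper if it has bounded curvature (Rosenberg \cite{Ro}, see also \cite{BJO}) or finite topology (Colding and Minicozzi \cite{CM}).

In a closed manifold, properness means compactness, and simple examples show that some assumptions are needed. An irrational hyperplane is dense in a flat torus. In the product of a hyperbolic surface with a circle, an embedded totally geodesic cylinder can spiral towards a torus. The round sphere contains complete non-compact minimal hypersurfaces of rotation with bounded curvature \cite{Ot}, but these intersect themselves. One is led to the following form of the problem: \emph{is every complete embedded minimal hypersurface of bounded curvature in $S^{n+1}$, or in any closed manifold of positive Ricci curvature, compact?}

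For surfaces the answer is yes (see Meeks and Rosenberg \cite{MR1}). The closure of a non-compact example would be a minimal lamination with a limit leaf. Such leaves are stable \cite{MPR}, and complete stable surfaces are excluded by Fischer-Colbrie and Schoen \cite{FS}. The same reasoning applies wherever stable hypersurfaces can be excluded, for instance in $S^{n+1}$ with $n\leq5$ by work of Catino, Mastrolia and Roncoroni \cite{CMR}. It cannot give the general case, because Chodosh, Li and Stryker \cite{CLS} found a complete two-sided stable minimal immersion into a closed manifold of positive Ricci curvature. To our knowledge the question has remained open, even for round spheres of large dimension.

We answer it in all dimensions, and also allow unbounded curvature and constant mean curvature. Hypersurfaces are connected and without boundary, $A$ is the second fundamental form, the mean curvature is the trace of $A$, and $\rho$ is the intrinsic distance from a fixed point. An \emph{embedding} is a homeomorphism onto its image, which need not be closed. A \emph{minimal lamination} is a non-empty closed set which is a disjoint union of complete injectively immersed minimal hypersurfaces, its leaves, with uniformly bounded $|A|$.

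\begin{theorem}\label{main}
Let $M$ be a closed connected Riemannian manifold of dimension $n+1\geq3$.
\begin{enumerate}[label={(\roman*)}]
\item\label{growth} Let $H\geq0$ be a constant with $\Ric_M>-H^2/n$. Every complete embedded hypersurface in $M$ of constant mean curvature $H$ which satisfies
\begin{equation}\label{linear}
|A|\leq C(1+\rho)\quad\text{for some constant }C
\end{equation}
is compact.
\item\label{lamination} If $\Ric_M>0$, every minimal lamination of $M$ consists of one compact leaf.
\item\label{injective} If $\Ric_M>0$, every complete injectively immersed minimal hypersurface in $M$ with bounded $|A|$ is compact.
\end{enumerate}
\end{theorem}

Item \ref{growth} applies to every $H$ in the sphere and to every $H>0$ in a flat torus. By the Gauss equation, \eqref{linear} says that the scalar curvature is at least $-C(1+\rho)^2$. No assumption is made on topology, index or volume growth, and since the closure is not known to be a lamination, the statement appears to be new even in $S^3$. We do not know whether the linear rate is optimal, or whether it suffices in \ref{injective}. Item \ref{injective} shows that a complete minimal hypersurface of constant scalar curvature in a sphere is closed if it has no self-intersections. For such hypersurfaces the complete version of Chern's problem (see \cite{LXXZ}) is therefore the same as the classical one.

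The proof does not use stability. Instead we estimate the radius of the balls which touch the hypersurface on one side and avoid its closure. Since $M$ has finite volume, this radius is essentially an integrable function on the hypersurface. Where it is small it behaves like a superharmonic function, and on a stochastically complete manifold a positive integrable superharmonic function is constant, by a theorem of Grigor'yan (see \cite{Gr}). We carry out this idea by comparison with explicit barriers. Section \ref{sec:graphs} estimates the mean curvature of normal graphs. In Section \ref{sec:balls} we use the maximum principle to bound the radius from below by resolvents of the Laplacian, and in Section \ref{sec:compact} we deduce compactness. Section \ref{sec:laminations} treats laminations.

Normal graphs and tubular neighbourhoods are familiar tools in half-space theorems and maximum principles at infinity, as in Meeks and Rosenberg \cite{MR2} and Mazet \cite{Ma}. Lemma \ref{closure} is a barrier principle of a known kind (compare \cite{GLMM}). For the foliated part of a lamination we use the integral formula of Oshikiri \cite{Os} together with Solomon's observation \cite{So} that minimal foliations are Lipschitz.

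\section{Barriers and normal graphs}\label{sec:graphs}

Fix $H\geq0$ and $\kappa>0$ with $\Ric_M\geq\kappa-H^2/n$. Let $F:\Sigma\to M$ be a complete immersed hypersurface with unit normal $\nu$ and mean curvature vector $H\nu$, which satisfies \eqref{linear}. We write $g$, $\nabla$ and $\Delta$ for the metric, connection and Laplacian of $\Sigma$, and $D$ for the connection of $M$. Positive constants $c$ and $C$ depend only on $M$ and $F$, and may change from line to line.

We need two standard facts. First, $\Ric_\Sigma\geq-C(1+\rho)^2$, so balls of radius $r\geq1$ about the base point have volume at most $e^{Cr^2}$. Hence $\Sigma$ is stochastically complete \cite[Theorem 9.1]{Gr}, which means that its heat semigroup preserves integrals. Equivalently \cite{PRS}, for every $C^2$ function $u$ which is bounded above there are points $x_j$ with
\begin{equation}\label{OY}
u(x_j)\to\sup u,\qquad \limsup\Delta u(x_j)\leq0.
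\end{equation}
Second, $\Sigma$ has bounded mean curvature in any Euclidean space containing $M$ isometrically. The Michael--Simon inequality \cite{MS} and Moser iteration then give
\begin{equation}\label{meanvalue}
u(x)\leq C\int_{B_1(x)}u
\end{equation}
for every non-negative subharmonic function on an intrinsic unit ball, with $C$ independent of $x$.

Let $X\subset M$ be closed. We say that $X$ has the \emph{barrier property} if the following holds. Whenever $p\in X$ and $f$ is smooth near $p$, with $f(p)=0$, $Df(p)\neq0$ and $f\geq0$ on $X$, we have
\begin{equation}\label{barrier}
-\Div\frac{Df}{|Df|}\leq H\quad\text{at }p.
\end{equation}
The left side is the mean curvature of $\{f=0\}$ in the direction of $Df$.

\begin{lemma}\label{closure}
The closure of $F(\Sigma)$ has the barrier property.
\end{lemma}

\begin{proof}
Call the closure $X$, suppose that \eqref{barrier} fails, and normalize $|Df(p)|=1$. Put $\psi=-f+\beta f^2-d(p,\cdot)^4$. At $p$ we have $D^2\psi=-D^2f+2\beta\,df\otimes df$. As $\beta\to\infty$, the sum of the $n$ smallest eigenvalues of this form tends to the trace of $-D^2f$ on $(Df)^\perp$, which exceeds $H$. So for large $\beta$ there is $\varepsilon>0$ such that
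$$
\tr_PD^2\psi-H|D\psi|\geq\varepsilon
$$
for every hyperplane $P$ at every point near $p$. Thus $\Delta(\psi\circ F)\geq\varepsilon$ wherever $F$ is near $p$. Also $\psi\leq-d(p,\cdot)^4$ on $X$ near $p$. Using a cutoff we can extend $\psi$ from a smaller neighbourhood to $M$ so that $\psi<0$ on $X\setminus\{p\}$. Then $\sup\psi\circ F=0$, and $F(x_j)\to p$ for every maximizing sequence. This contradicts \eqref{OY}.
\end{proof}

By \eqref{linear} and elliptic regularity, the ball of radius $c/(1+\rho(x))$ about any point $x\in\Sigma$ is a graph in normal coordinates, with uniform bounds on all derivatives after rescaling to unit size. Cover $\Sigma$ by such balls, with centres $x_i$ and bounded overlap, and take a subordinate partition of unity with $|\nabla^k\chi_i|\leq C(1+\rho)^k$ for $k=1,2$. Define $\Lambda=2+\sum_i\chi_i\rho(x_i)$. On the support of $\chi_i$ we have $|\rho-\rho(x_i)|\leq c/(1+\rho(x_i))$, so
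\begin{equation}\label{weight}
1+\rho\leq\Lambda\leq3+\rho,\qquad|\nabla\Lambda|\leq C,\qquad|\nabla^2\Lambda|\leq C\Lambda.
\end{equation}

Let $E(x,t)=\exp_{F(x)}(t\nu(x))$. For $r=c/\Lambda(x)$, this map takes $B_r(x)\times(-r,r)$ diffeomorphically onto an open set containing the ball of radius $cr$ about $F(x)$. The metric of $M$ pulls back to $dt^2+g_t$ with $\frac12g\leq g_t\leq2g$. Write $\partial_tg_t=-2A_t$ and $H_t=\tr_{g_t}A_t$, so that $H_0=H$. With $\alpha=1+|A|$, the rescaled bounds and the Riccati equation give, for $0\leq t\leq c/\Lambda$,
\begin{equation}\label{fermi}
|A_t-A|\leq C\alpha^2t,\quad |A_t|\leq C\alpha,\quad|\nabla A_t|\leq C\Lambda^2,\quad|\nabla g_t|\leq C\Lambda^2t,
\end{equation}
and
\begin{equation}\label{riccati}
\partial_tH_t=|A_t|^2_{g_t}+\Ric_M(\partial_t,\partial_t).
\end{equation}

Let $\cH[v]$ be the mean curvature of the graph $t=v(x)$ in the direction of increasing $t$, that is, the left side of \eqref{barrier} for $f=t-v(x)$. The following estimate is valid up to heights comparable with $1/\Lambda$, which is what allows linear growth in Theorem \ref{main}.

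\begin{proposition}\label{graph}
There are positive constants $\theta$, $c_1$ and $C_1$ such that
$$
\cH[v]\geq H+c_1v+\Delta v-C_1\left(v|\nabla^2v|^2+\Lambda|\nabla v|^2\right)
$$
at every point where $0<\Lambda v\leq\theta$, $|\nabla v|\leq\theta$ and $|\nabla^2v|\leq\Lambda$.
\end{proposition}

\begin{proof}
Let $\nabla_t$ and $\Delta_t$ refer to $g_t$, and put $W^2=1+|\nabla_tv|_{g_t}^2$. Evaluating at $t=v(x)$, we have
$$
\cH[v]=\frac{H_t+\Delta_tv}{W}+\frac{(A_t-\nabla_t^2v)(\nabla_tv,\nabla_tv)}{W^3}.
$$
Since $A_t$ and $\nabla_t^2v$ are bounded by $C\Lambda$, this gives
\begin{equation}\label{H1}
\cH[v]\geq H_t+\Delta_tv-C\Lambda|\nabla v|^2.
\end{equation}

For every unit vector $e$ we have $|A|^2+\Ric_M(e,e)\geq\max\{\kappa,|A|^2-C\}\geq c\alpha^2$. For $0\leq t\leq v$, \eqref{fermi} shows that $|A_t|_{g_t}^2$ differs from $|A|^2$ by at most $C\theta\alpha^2$. So for all small $\theta$, \eqref{riccati} yields
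\begin{equation}\label{H2}
H_t\big|_{t=v}\geq H+2c_1\alpha^2v
\end{equation}
with a fixed $c_1>0$.

It remains to compare $\Delta_t$ with $\Delta$. The variation of the Laplacian is
$$
\partial_t(\Delta_tv)=2\langle A_t,\nabla_t^2v\rangle_{g_t}+\langle2\Div_tA_t-dH_t,dv\rangle_{g_t}.
$$
The Codazzi equation gives $|\Div_tA_t-dH_t|\leq C$. Since $H_0$ is constant, differentiating \eqref{riccati} gives $|dH_t|\leq C\alpha\Lambda^2t$. Also $|\nabla_t^2v-\nabla^2v|\leq C\Lambda^2t|\nabla v|$ by \eqref{fermi}. Integrating from $0$ to $v$, we obtain
$$
|\Delta_tv-\Delta v|\leq C\left(\alpha v|\nabla^2v|+v|\nabla v|+\alpha\Lambda^2v^2|\nabla v|\right).
$$
The first term on the right is at most $\frac12c_1\alpha^2v+Cv|\nabla^2v|^2$. For the others we use $v|\nabla v|\leq\theta\alpha^2v$ and
$$
\alpha\Lambda^2v^2|\nabla v|=(\Lambda v)^{3/2}\,(\alpha\sqrt v)\,(\sqrt\Lambda\,|\nabla v|)\leq\theta\left(\alpha^2v+\Lambda|\nabla v|^2\right).
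$$
The result follows from \eqref{H1} and \eqref{H2} when $\theta$ is small, since $\alpha\geq1$.
\end{proof}

\section{A lower bound for the radius of touching balls}\label{sec:balls}

In this section we assume that $\Sigma$ is not compact, and that $X$ is a closed set with the barrier property which contains $F(\Sigma)$. We also assume that $\Sigma$ is \emph{isolated in $X$ on the side of $\nu$}: for each compact subset of $\Sigma$ there is $\varepsilon>0$ such that $E(x,t)\notin X$ whenever $x$ lies in that subset and $0<t\leq\varepsilon$.

Fix a smooth function $\varphi\geq0$ supported in $\{\rho<1\}$ with $\int_\Sigma\varphi=1$. For $0<\lambda\leq1$ let $u_\lambda=\int_0^\infty e^{-\lambda t}e^{t\Delta}\varphi\,dt$. This function is smooth and positive, and by stochastic completeness
\begin{equation}\label{resolvent}
\Delta u_\lambda=\lambda u_\lambda-\varphi,\qquad\lambda\int_\Sigma u_\lambda=1.
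\end{equation}
The Harnack and Schauder estimates on balls of radius $c/\Lambda$ give
\begin{equation}\label{harnack}
|\nabla^ku_\lambda|\leq C\Lambda^ku_\lambda\quad\text{on }\{\rho\geq2\},\qquad k=1,2,3.
\end{equation}
Here and below the constants are independent of $\lambda$.

\begin{lemma}\label{tail}
If $\rho(x)\geq8$, then
$$
\Lambda(x)u_\lambda(x)\leq C\int_{\{\rho>\rho(x)/4\}}u_\lambda.
$$
In particular $\Lambda u_\lambda\to0$ at infinity.
\end{lemma}

\begin{proof}
The function $u_\lambda$ is integrable, and is subharmonic on $\{\rho>1\}$, so it tends to zero at infinity by \eqref{meanvalue}. Put $R=\rho(x)$. By the maximum principle, each sphere $\{\rho=r\}$ with $R/2\leq r\leq R$ contains a point where $u_\lambda\geq u_\lambda(x)$. Choose one for each $r=R/2+2j$ with $0\leq j\leq R/4$. The unit balls about these points are disjoint and lie in $\{\rho>R/4\}$, and there are at least $R/4$ of them. Now sum \eqref{meanvalue} over these balls.
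\end{proof}

For a small $\delta>0$ we can therefore define
\begin{equation}\label{normalize}
U_\lambda=b_\lambda u_\lambda,\qquad\text{where $b_\lambda>0$ is chosen so that }\max_\Sigma\Lambda U_\lambda=\delta.
\end{equation}

\begin{proposition}\label{collar}
If $\delta$ is sufficiently small, independently of $\lambda$, then $E(x,t)\notin X$ whenever $\rho(x)\geq2$ and $0<t<U_\lambda(x)$.
\end{proposition}

\begin{proof}
Write $U=U_\lambda$ and work on $\{\rho\geq2\}$, where $\Delta U=\lambda U$. To absorb the error terms in Proposition \ref{graph} we correct $U$ to
$$
w=U+\Lambda^{-1}|\nabla U|^2+K\Lambda U^2,
$$
where $K\geq1$ will be fixed first and then $\delta\leq1/K$. The constants $C$ in this proof are independent of $K$ and $\delta$. By \eqref{harnack} and \eqref{normalize} we have $|\nabla^kU|\leq C\delta\Lambda^{k-1}$ for $k\leq3$. For small $\delta$ it follows from \eqref{weight} and \eqref{harnack} that $U\leq w\leq3U$ and
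\begin{equation}\label{dw}
|\nabla w|\leq C\left(|\nabla U|+U\right),\qquad|\nabla^2w|\leq C\left(|\nabla^2U|+\Lambda|\nabla U|+U\right).
\end{equation}
The Bochner formula, the bound $\Ric_\Sigma\geq-C\Lambda^2$ and \eqref{weight} give
\begin{align*}
\Delta\left(\Lambda^{-1}|\nabla U|^2\right)&\geq\Lambda^{-1}|\nabla^2U|^2-C\Lambda|\nabla U|^2,\\
\Delta\left(\Lambda U^2\right)&\geq\Lambda|\nabla U|^2-C\Lambda U^2.
\end{align*}
Hence
\begin{equation}\label{Lw}
\Delta w\geq\lambda U+\Lambda^{-1}|\nabla^2U|^2+(K-C)\Lambda|\nabla U|^2-CK\Lambda U^2.
\end{equation}

Let $\eta>0$ and $0<s\leq1$, and consider $v=s(w-\eta)$ on the set where $w>\eta$. For small $\delta$ this function satisfies the hypotheses of Proposition \ref{graph}. Since $v\leq3\delta/\Lambda$, \eqref{dw} gives
$$
v|\nabla^2v|^2+\Lambda|\nabla v|^2\leq Cs\left(\delta\Lambda^{-1}|\nabla^2U|^2+\Lambda|\nabla U|^2+\Lambda U^2\right).
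$$
We now fix $K$ large, and then take $\delta$ small, so that the derivative terms are absorbed by those in \eqref{Lw}. This leaves
\begin{equation}\label{key}
\cH[v]-H\geq c_1v+sU(\lambda-C_2\Lambda U),
\end{equation}
where $C_2$ is independent of $\delta$, $\lambda$, $\eta$ and $s$. We decrease $\delta$ so that $C_2\delta\leq c_1/2$, and so that $E(x,t)\notin X$ for $\rho(x)\leq3$ and $0<t\leq3\delta$.

The set $\{C_2\Lambda U\geq\lambda\}$ is compact by Lemma \ref{tail}, so $U\geq2\eta$ on it for all sufficiently small $\eta$. For such $\eta$ the right side of \eqref{key} is positive. Indeed, where $w\geq2\eta$ we have $c_1v\geq c_1sU/2\geq C_2s\Lambda U^2$, and where $w<2\eta$ we have $C_2\Lambda U<\lambda$. Thus
\begin{equation}\label{strict}
\cH[s(w-\eta)]>H\quad\text{on }\{\rho\geq2,\ w>\eta\},\qquad0<s\leq1.
\end{equation}

Suppose that the set
$$
T=\{(x,t):\ \rho(x)\geq2,\ \ 0<t\leq w(x)-\eta,\ \ E(x,t)\in X\}
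$$
is not empty. Since $w\to0$ at infinity, $x$ ranges over a bounded set. By isolation $t$ is then bounded away from zero, so $T$ is compact. Let $s\in(0,1]$ be the minimum of $t/(w(x)-\eta)$ on $T$, attained at $(x_0,t_0)$. Our choice of $\delta$ forces $\rho(x_0)>3$. Using $E$ as a chart near $(x_0,t_0)$, the function $f=t-s(w(x)-\eta)$ is non-negative on $X$ and vanishes at $E(x_0,t_0)$. So \eqref{strict} contradicts the barrier property.

Therefore $T$ is empty for all small $\eta$, and the result follows since $w\geq U$.
\end{proof}

\begin{corollary}\label{balls}
If $\delta$ is sufficiently small, $\rho(x)>3$ and $0<t<U_\lambda(x)/4$, then the closed ball of radius $t$ about $E(x,t)$ meets $X$ only at $F(x)$.
\end{corollary}

\begin{proof}
Since $\Lambda(x)t<\delta$, the ball lies in the chart given by $E$ about $x$. Let $q=E(y,\tau)$ be a point of the ball. Then $d_\Sigma(x,y)\leq Ct$, so $\rho(y)\geq2$, and $U_\lambda(y)\geq U_\lambda(x)/2>2t$ by \eqref{harnack}. The last coordinate has unit gradient, so $0\leq\tau\leq2t$. If $\tau=0$, the minimizing geodesic from $E(x,t)$ to $q$ follows this gradient, and so $q=F(x)$. If $\tau>0$, then $q\notin X$ by Proposition \ref{collar}.
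\end{proof}

\section{Compactness}\label{sec:compact}

We now compare the volume swept out by the centres of these balls with the volume of $M$.

\begin{theorem}\label{compact}
Let $F:\Sigma\to M$ be as in Section \ref{sec:graphs}, and suppose that $x\mapsto(F(x),\nu(x))$ is injective. Let $X\supset F(\Sigma)$ be a closed set with the barrier property, in which $\Sigma$ is isolated on the side of $\nu$. Then $\Sigma$ is compact.
\end{theorem}

\begin{proof}
Suppose not. Fix $\delta$ as in Corollary \ref{balls}, smaller than the injectivity radius of $M$, and let $h=\sup_{0<\lambda\leq1}U_\lambda$. This function is lower semicontinuous, and $h\leq\delta/\Lambda$. Consider the open set
$$
\mathcal U=\{(x,t):\ \rho(x)>3,\ \ 0<t<h(x)/4\}.
$$
If $z=E(x,t)$ with $(x,t)\in\mathcal U$, then $F(x)$ is the unique nearest point of $X$ to $z$, by Corollary \ref{balls}. So $z$ determines $F(x)$, $t$ and $\nu(x)$, and therefore $x$. Thus $E$ is injective on $\mathcal U$. Its Jacobian is at least $2^{-n/2}$, so $\int_{\{\rho>3\}}h\leq C\Vol(M)$. As $h$ is bounded, we conclude that
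\begin{equation}\label{L1}
\int_\Sigma h<\infty.
\end{equation}

Let $x_\lambda$ be a point where $\Lambda U_\lambda=\delta$. If $\rho(x_\lambda)\geq8$, Lemma \ref{tail} gives
$$
\delta\leq C\int_{\{\rho>\rho(x_\lambda)/4\}}h.
$$
By \eqref{L1} the points $x_\lambda$ therefore stay in a compact set. On the other hand, \eqref{resolvent} gives
$$
b_\lambda=\lambda\int_\Sigma U_\lambda\leq\lambda\int_\Sigma h,
$$
so $\Delta U_\lambda=\lambda U_\lambda-b_\lambda\varphi$ tends to zero uniformly as $\lambda\to0$. Along a subsequence, $x_\lambda\to x_*$ and $U_\lambda$ converges locally uniformly to a harmonic function $U_*$ on $\Sigma$ with
$$
0\leq U_*\leq\delta/\Lambda,\qquad U_*(x_*)=\delta/\Lambda(x_*)>0.
$$
This function tends to zero at infinity and has a positive maximum, which contradicts the strong maximum principle.
\end{proof}

\section{Minimal laminations}\label{sec:laminations}

Suppose now that $H=0$ and $\Ric_M\geq\kappa>0$, and let $X$ be a minimal lamination. Every point of $X$ lies on a leaf, so $X$ has the barrier property by the ordinary maximum principle.

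We recall the local structure of $X$ (compare \cite{So}). Let $F:\Sigma\to M$ be a leaf with a local unit normal, and suppose that $E(x,t)\in X$ with $t>0$ small. The local sheet of $X$ through $E(x,t)$ is disjoint from the one through $F(x)$. By the curvature bound the two sheets are nearly parallel, so the first is the normal graph of a positive function $v$ over a ball of fixed radius about $x$. Since both are minimal, $v$ satisfies a linear uniformly elliptic equation with bounded coefficients. The Harnack inequality and the interior gradient estimate give uniform constants $r_0$ and $C$ with
\begin{equation}\label{sheets}
0<v\leq Ct,\qquad|\nabla v|\leq Ct\qquad\text{on }B_{r_0}(x).
\end{equation}
In particular the tangent planes of the leaves form a Lipschitz field on $X$.

\begin{lemma}\label{boundary}
If $X\neq M$, there is a compact leaf $\Gamma$ with $\partial X\subset\Gamma$.
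\end{lemma}

\begin{proof}
Let $z\notin X$ and let $p$ be a nearest point of $X$ to $z$. A minimizing geodesic from $p$ to $z$ leaves $p$ in a direction $\nu_0$ normal to the leaf $L$ through $p$. Let $\Sigma$ be the component of the unit normal bundle of $L$ which contains $(p,\nu_0)$. It covers $L$ once or twice, and $(F,\nu)$ is injective.

Let $N$ be the set of $x\in\Sigma$ such that $E(x,t_j)\in X$ for some sequence $t_j\downarrow0$. By \eqref{sheets}, $x\in N$ implies $B_{r_0}(x)\subset N$, so $N$ is open and closed. It does not contain $(p,\nu_0)$, so it is empty. If $x_j\to x$ and $t_j\downarrow0$ with $E(x_j,t_j)\in X$, then \eqref{sheets} would again give $x\in N$. Hence $\Sigma$ is isolated on the side of $\nu$, and $L$ is compact by Theorem \ref{compact}.

By Frankel's theorem \cite{Fr}, any two closed minimal hypersurfaces in $M$ intersect. So there is only one compact leaf $\Gamma$, and it contains all the nearest points $p$. These are dense in $\partial X$.
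\end{proof}

\begin{proposition}\label{oneleaf}
The lamination $X$ consists of one compact leaf.
\end{proposition}

\begin{proof}
Let $\Gamma$ be as in Lemma \ref{boundary}, or let $\Gamma=\emptyset$ if $X=M$. Then $\Omega=X\setminus\Gamma$ is open and $\partial\Omega\subset\Gamma$. We must show that $\Omega$ is empty.

Locally in $\Omega$ the leaves have a Lipschitz unit normal $\nu$. The vector field $Z=D_\nu\nu$ does not depend on the sign of $\nu$, so it is defined almost everywhere on $\Omega$. It is bounded and orthogonal to $\nu$. The identity
$$
\Div\left(D_\nu\nu-(\Div\nu)\nu\right)=\Ric_M(\nu,\nu)+\tr(D\nu\circ D\nu)-(\Div\nu)^2
$$
holds for all smooth vector fields. By approximation in $W^{1,2}$ it holds for Lipschitz ones in the sense of distributions. Where $\nu$ is differentiable, $D\nu$ takes values in $\nu^\perp$, and its restriction to $\nu^\perp$ is the shape operator of the leaf up to sign. So $\Div\nu=0$ and
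\begin{equation}\label{divZ}
\Div Z=\Ric_M(\nu,\nu)+|A|^2\geq\kappa.
\end{equation}

If $X=M$, integrating \eqref{divZ} gives a contradiction. Otherwise let $d$ be the distance from $\Gamma$. Since the tangent planes are Lipschitz on $X$, we have $|\langle Z,Dd\rangle|\leq Cd$ near $\Gamma$. We test \eqref{divZ} with $\chi=\min\{1,(d/\varepsilon-1)_+\}$, which has compact support in $\Omega$, and obtain
$$
\kappa\int_\Omega\chi\leq-\int_\Omega\langle Z,D\chi\rangle\leq C\Vol\{d<2\varepsilon\}.
$$
Letting $\varepsilon\to0$ shows that the open set $\Omega$ has volume zero, so it is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For \ref{growth}, let $X$ be the closure of the hypersurface. If $H>0$, let $\nu$ be the direction of the mean curvature vector. If $H=0$, choose either unit normal, passing to the two-sided double cover if necessary; this preserves \eqref{linear}. In each case $(F,\nu)$ is injective, and $X$ has the barrier property by Lemma \ref{closure}. Since the hypersurface is embedded, each of its points has a neighbourhood in $M$ which meets $X$ in a single local sheet. It is therefore isolated in $X$ on the side of $\nu$, and Theorem \ref{compact} applies.

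Item \ref{lamination} is Proposition \ref{oneleaf}.

For \ref{injective} we use the standard fact that the closure is a minimal lamination. Indeed, by the curvature bound, every point of the closure is the centre of a minimal disc of fixed size which is a smooth limit of discs in the hypersurface. Two limit discs cannot cross, because the hypersurface has no self-intersections. By the maximum principle they agree near any common interior point. They therefore fit together into disjoint complete injectively immersed leaves of bounded curvature, one of which is the given hypersurface. By \ref{lamination} it is compact.
\end{proof}

\begin{thebibliography}{GLMM}

\bibitem[BJO]{BJO} G. P. Bessa, L. P. Jorge and G. Oliveira-Filho, \emph{Half-space theorems for minimal surfaces with bounded curvature}, J. Differential Geom. 57 (2001).

\bibitem[CMR]{CMR} G. Catino, P. Mastrolia and A. Roncoroni, \emph{Two rigidity results for stable minimal hypersurfaces}, Geom. Funct. Anal. 34 (2024).

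\bibitem[CLS]{CLS} O. Chodosh, C. Li and D. Stryker, \emph{Complete stable minimal hypersurfaces in positively curved 4-manifolds}, arXiv:2202.07708.

\bibitem[CM]{CM} T. H. Colding and W. P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. 167 (2008).

\bibitem[FS]{FS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980).

\bibitem[Fr]{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).

\bibitem[GLMM]{GLMM} E. S. Gama, J. H. de Lira, L. Mari and A. A. de Medeiros, \emph{A barrier principle at infinity for varifolds with bounded mean curvature}, J. Lond. Math. Soc. 105 (2022).

\bibitem[Gr]{Gr} A. Grigor'yan, \emph{Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds}, Bull. Amer. Math. Soc. 36 (1999).

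\bibitem[JX]{JX} L. P. Jorge and F. Xavier, \emph{A complete minimal surface in $\RR^3$ between two parallel planes}, Ann. of Math. 112 (1980).

\bibitem[LXXZ]{LXXZ} J. Li, H. Xu, Z. Xu and E. Zhao, \emph{On Chern conjecture for complete minimal hypersurfaces with constant scalar curvature in spheres}, arXiv:2611.40480.

\bibitem[Ma]{Ma} L. Mazet, \emph{A general halfspace theorem for constant mean curvature surfaces}, Amer. J. Math. 135 (2013).

\bibitem[MPR]{MPR} W. H. Meeks III, J. P\'erez and A. Ros, \emph{Limit leaves of an $H$ lamination are stable}, J. Differential Geom. 84 (2010).

\bibitem[MR1]{MR1} W. H. Meeks III and H. Rosenberg, \emph{The minimal lamination closure theorem}, Duke Math. J. 133 (2006).

\bibitem[MR2]{MR2} W. H. Meeks III and H. Rosenberg, \emph{Maximum principles at infinity}, J. Differential Geom. 79 (2008).

\bibitem[MS]{MS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\RR^n$}, Comm. Pure Appl. Math. 26 (1973).

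\bibitem[Na]{Na} N. Nadirashvili, \emph{Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces}, Invent. Math. 126 (1996).

\bibitem[Os]{Os} G. Oshikiri, \emph{A remark on minimal foliations}, T\^ohoku Math. J. 33 (1981).

\bibitem[Ot]{Ot} T. Otsuki, \emph{Minimal hypersurfaces in a Riemannian manifold of constant curvature}, Amer. J. Math. 92 (1970).

\bibitem[PRS]{PRS} S. Pigola, M. Rigoli and A. G. Setti, \emph{A remark on the maximum principle and stochastic completeness}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem[Ro]{Ro} H. Rosenberg, \emph{Intersection of minimal surfaces of bounded curvature}, Bull. Sci. Math. 125 (2001).

\bibitem[So]{So} B. Solomon, \emph{On foliations of $\RR^{n+1}$ by minimal hypersurfaces}, Comment. Math. Helv. 61 (1986).

\end{thebibliography}
\end{document}
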